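\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,times}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\def\Q{{\mathbb Q}}\def\Z{{\mathbb Z}}\def\R{{\mathbb R}}\def\C{{\mathbb C}}
\def\E{{\mathbb E}}\def\P{{\mathbb P}}\def\O{{\mathscr O}}
\def\cX{{\mathscr X}}\def\cU{{\mathscr U}}\def\cL{{\mathscr L}}
\def\cA{{\mathscr A}}\def\cF{{\mathscr F}}\def\cH{{\mathscr H}}
\def\cP{{\mathscr P}}\def\cT{{\mathscr T}}\def\cN{{\mathscr N}}\def\cC{{\mathscr C}}
\def\dv{\operatorname{div}}\def\ord{\operatorname{ord}}\def\Nm{{\mathrm N}}
\def\Sha{{\mathrm{Sha}}}\def\reg{{\mathrm{reg}}}\def\ve{\varepsilon}\def\l{\lambda}

\begin{document}
\title[Selmer groups for $K_2$ of curves]{Selmer groups and syntomic regulators for $K_2$ of curves via smooth numbers}
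\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that the Selmer group which receives the $p$-adic regulator on $K_2$ of a curve of genus $g$ over a number field $k$ has dimension $g[k:\Q]$, as predicted by Bloch and Kato. There is no hypothesis on the curve, the field or the prime.
\end{abstract}
\maketitle

\section{Introduction}
In \cite{AM}, Asakura and Miyatani computed the syntomic regulator of a $K_2$-symbol on the fibers of the hypergeometric fibration
\[
y^N=x(1-x)^{N-1}(1-\l x).
\]
According to the $p$-adic Beilinson conjecture \cite{PR}, determinants of such regulators give non-critical values of $p$-adic $L$-functions. For a curve $X$ of genus $g$ over a number field $k$ the determinant has size $g[k:\Q]$. Behind this number stands a prediction of Bloch and Kato \cite{BK}. The syntomic regulator on the integral part of $K_2(X)$ factors through a Selmer group, and one expects
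\begin{equation}\label{bk}
\dim H^1_f(k,H^1(\overline X,\Q_p(2)))=g[k:\Q].
\end{equation}
The inequality $\geq$ follows from an Euler characteristic formula. The inequality $\leq$ amounts to a vanishing statement of the kind conjectured by Jannsen \cite{Ja}. Its analogue for $K_2(k)$ is the theorem of Garland and Tate \cite{Ga}, \cite{Ta}. For modular and CM elliptic curves, Euler systems reduce it to the non-vanishing of a zeta element (\cite{Ka2}, \cite{Ki}). For a general curve no Euler system is known, nor is the analytic continuation of the $L$-function.

In this paper we prove \eqref{bk} for every curve, every number field and every prime $p$ (Theorem \ref{main}). It follows that the syntomic regulators of any $g[k:\Q]+1$ integral elements of $K_2(X)$ are linearly dependent, and that the integral part of $K_2(X)$, if finitely generated, has rank at most $g[k:\Q]$ (Corollary \ref{cor1}). Bloch and Kato also conjecture that $K_2$ maps isomorphically onto the Selmer group. We do not prove this.

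The proof uses no automorphic forms. It rests on the distribution of {\it smooth numbers}, that is, numbers without large prime factors. On a regular model of $X$ we consider the real-valued solutions of the reciprocity law for tame symbols, and we show that they are all trivial (\S\ref{rec}). To do this we intersect many curves of small height with many curves of much larger height. Whenever two of them meet only at small primes, we get a linear equation, and there are far more equations than unknowns. We show that the equations are equidistributed (\S\ref{smooth}). Averaging then reduces them to a finite system at the archimedean place, which can be solved directly (\S\ref{pencil}, \S\ref{pf1}). Finally we pass to Galois cohomology by Kato's Hasse principle (\S\ref{pf2}).

Collecting relations from smooth values is the idea of the number field sieve \cite{LL}, and Zagier used a similar count to produce elements of Bloch groups \cite{Za}. The relation between Selmer groups and the motivic cohomology of a model is studied in \cite{SS} and \cite{Sa}, and \S\ref{pf2} follows that line.

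\subsection*{Notation}
The letter $p$ is kept for the coefficients of cohomology, and $\ell$ denotes any prime. We write $\kappa(Z)$ for the function field of an integral scheme $Z$, $\Nm$ for the norm to $\Q$, and $\E$ for an average. For a variety $X$ over $k$ we put $\overline X=X\times_k\overline k$. For a finite set $S$ of places, $G_S$ is the Galois group of the maximal extension unramified outside $S$, and $\Sha^i\subset H^i(G_S,-)$ is the kernel of localization at $S$.

\section{Milnor's $K$-theory and reciprocity systems}\label{rec}
Let $\cX$ be a regular scheme, projective and flat over $\Z$, whose generic fiber $X$ is a geometrically connected curve. Let $F$ be its function field.

\subsection{The group $SK(\cX)$}
We denote by $SK(\cX)$ the middle homology of
\[
K_2(F)\xrightarrow{\ \partial\ }\bigoplus_D\kappa(D)^\times\xrightarrow{\ \dv\ }\bigoplus_y\Z,
\]
where $D$ runs over the integral curves on $\cX$, $y$ runs over the closed points, and $\partial$ is the tame symbol. The expectation that this group is small goes back to Bloch \cite{Bl}.

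\begin{thm}\label{sk}
$SK(\cX)$ is a torsion group.
\end{thm}

\begin{defn}
A {\rm reciprocity system} is a family of homomorphisms $c_D:\kappa(D)^\times\to\R$ whose sum vanishes on the image of $\partial$. It is {\rm trivial} if $c_D(u)=\sum_yb(y)\ord_y(u)$ for a function $b$ on the closed points.
\end{defn}

Theorem \ref{sk} says that every reciprocity system is trivial. For a rational section $f$ of a line bundle with divisor $\sum n_DD$, put $c_f(h)=\sum n_Dc_D(h|_D)$. If the divisors of $h,h'\in F^\times$ have no common component, then
\begin{equation}\label{weil}
c_h(h')=c_{h'}(h).
\end{equation}

We use two standard facts. Let $\cL$ be ample.
\begin{itemize}
\item[(a)] If $Z\subset\cX$ is finite over $\Z$, then $\mathrm{Pic}(Z)$ is finite, and all sections of $\cL^N|_Z$ extend to $\cX$ when $N$ is large.
\item[(b)] Let $S$ be a finite set of primes containing the bad ones. If the divisor of a rational section has no vertical component over $S$, it becomes horizontal after multiplication by a rational number prime to $S$.
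\end{itemize}
Together with prime avoidance and weak approximation, (b) provides the auxiliary functions and sections with horizontal divisor which are chosen below.

\subsection{Reduction to units}
The following is the main technical result. It is proved in \S\S\ref{pencil}--\ref{pf1}.

\begin{prop}\label{key}
Let $c$ be a reciprocity system, $\cL$ an ample line bundle, $D$ a reduced horizontal divisor, and $\omega$ a nowhere vanishing section of $\cL|_D$. Then there are $N>0$ and $f\in H^0(\cX,\cL^N)$ such that $f|_D=\omega^N$, the divisor of $f$ is horizontal, and for each of its components $E$ the map $c_E$ kills the units of the ring of integers of $\kappa(E)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{sk}, granting Proposition \ref{key}]
{\it Step 1: $c_{D_0}$ kills the units, for every horizontal curve $D_0$.} Let $u$ be such a unit. Choose $h\in F^\times$ with horizontal divisor and $\ord_{D_0}h\neq0$, and let $D$ be the support of this divisor. A power of $(u,1,\ldots,1)$ is a unit $\tilde u$ on $D$. By (a) we may assume that $\cL|_D$ has a generator $\omega$. Proposition \ref{key}, applied to $\omega$ and $\tilde u\omega$, gives $(f,N)$ and $(f',N')$. The function $h'=f'^N/f^{N'}$ restricts to $\tilde u^{NN'}$ on $D$. Since $h$ is a unit along $\dv h'$, we have $c_{h'}(h)=0$. Hence $c_{D_0}(u)=0$ by \eqref{weil}.

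{\it Step 2: horizontal curves.} By Step 1 we can write
\[
c_D(u)=\sum_\beta c(\beta)(u)_\beta,\qquad (u)_\beta=[\kappa(\beta):\kappa(y)]\ord_\beta(u).
\]
Here $\beta$ runs over the finite places of $\kappa(D)$, viewed as analytic branches, and $y\in\cX$ is the center of $\beta$. We claim that $c(\beta)$ depends only on $y$.

Choose $g_1,g_2\in\mathfrak m_y$ with horizontal divisors on $\cX$, such that $g_1$ vanishes on $\beta$ and $g_2$ is a regular parameter, with branch $\beta_0$. Let $\varphi\in\mathfrak m_y$ be analytically irreducible and prime to $g_1g_2$, and let $n_i$ be its intersection number with $g_i$ at $y$. Put $M_i=n_i^{-1}\sum c(\beta')(\varphi)_{\beta'}$, summed over the branches of $g_i$ at $y$ with their multiplicities. Then $M_2=c(\beta_0)$, and $M_1\to c(\beta)$ as $\varphi$ tends to the equation of $\beta$ in $\widehat\O_y$. So it is enough to show $M_1=M_2$.

The function $h=g_1^{n_2}/g_2^{n_1}$ has order zero on the branch of $\varphi$. Blow up over $y$ until $h$ is a morphism to $\P^1$ there. Then $h$ is a unit at the point where the strict transform of $\varphi$ meets the exceptional locus. Let $Z$ be the reduced union of the divisors of $g_1,g_2$ and of an ample horizontal divisor which misses $y$. By (a) there is $N>0$ with the following property. For any $e$ there are sections $f,f'$ of one power of $\cL$ such that $f'$ has no zero on $Z$, $f$ has no zero on $Z\setminus\{y\}$, and near $y$ the section $f$ agrees with $\varphi^N$ times a generator, both on $Z$ and modulo $\mathfrak m_y^e$. Their divisors are horizontal. For large $e$ the strict transforms of $f$ and $\varphi$ meet the exceptional locus at the same point. Thus $h$ is a unit in the ring of integers of each component of $\dv f$ and $\dv f'$. By Step 1 and \eqref{weil}, $0=c_h(f/f')=Nn_1n_2(M_1-M_2)$.

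{\it Step 3: vertical curves.} Subtracting a trivial system, we may assume $c_D=0$ for all horizontal $D$. Let $D$ be a component of the fiber over $\ell$, and $u\in\kappa(D)^\times$. Choose $h$ with horizontal divisor which restricts, up to constants, to $u$ on $D$ and to $1$ on the other components of that fiber. The symbol $\{h,\ell\}$ shows $c_D(u)=0$.
\end{proof}

\section{Main Theorem}
For a $p$-adic representation $V$ of a number field $k$, let $H^1_f(k,V)$ be the Selmer group of \cite{BK}. It consists of the classes which are unramified at the places $v\nmid p$ and die in $H^1(k_v,V\otimes B_{\mathrm{crys}})$ at the places $v\mid p$.

\begin{thm}\label{main}
Let $X$ be a smooth projective geometrically connected variety over a number field $k$, with Albanese variety of dimension $g$. Let $p$ be any prime, and $V=H^1(\overline X,\Q_p)$. Then
\[
H^1_f(k,V)=0,\qquad \dim H^1_f(k,V(2))=g[k:\Q].
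\]
\end{thm}

A polarization identifies $V(2)^*(1)$ with $V$. The formula \cite[II.2.2.2]{FP} gives
\[
\dim H^1_f(k,V(2))-\dim H^1_f(k,V)=2g[k:\Q]-g[k:\Q],
\]
where the two terms on the right come from the places over $p$ and over $\infty$. So it is enough to prove the vanishing. We may replace $X$ by its Albanese variety, and then by the Weil restriction to $\Q$, by Shapiro's lemma. By Bertini, Lefschetz and Poincar\'e, $H^1$ of an abelian variety is a direct summand of $H^1$ of a smooth complete intersection curve through the origin. Thus {\it we may assume that $k=\Q$ and that $X$ is a curve with a rational point}.

\section{A pencil and its archimedean relations}\label{pencil}
From here to the end of \S\ref{pf1} we keep the data of Proposition \ref{key}.

\subsection{A finite morphism to $\P^1_\Z$}
We use the construction of \cite{CMPT}. Choose a section $G$ of a power of $\cL$ whose divisor is horizontal and has no component in common with $D$. By (a), for a suitable large $N$ there is a section $G_0$, of the same degree as $G_1=G^N$, with no zero on $\dv G$. Then
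\[
t=G_0/G_1:\cX\longrightarrow\P^1_\Z
\]
is finite and flat, of degree $n\geq3$. Adding a general multiple of $G$ to $G_0$, we may assume that $t$ is injective on $D(\C)$ and simply branched over $\mathbb A^1(\C)$. Its geometric monodromy group is then $S_n$. We write $\O(1)$ for $t^*\O(1)$, a power of $\cL$.

For a primitive vector $a=(a_0,a_1)\in\Z^2$ put $G_a=a_1G_0-a_0G_1$, and let $\cX_a=\operatorname{Spec}O_a$ be its divisor. Put $K_a=O_a\otimes\Q$. The vector $a$ trivializes $\O(1)$ on $\cX_a$, so a section $f$ of $\O(d)$ has a value $f(a)\in O_a$. For example $G_{a'}(a)=\pm\det(a,a')$. Fix a non-zero binary form $\Delta$ such that $\Delta(a)$ is divisible by the discriminant of $O_a$ and lies in the ideal of $D\cap\cX_a$.

Fix a large $d$, so that in particular $\O(d')$ and $\O(d')(-D)$ are very ample and have no $H^1$ for $d'\geq d-3$. For a section $f$ of $\O(d)$ put $\hat f=f/G_1^d$.

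\subsection{A rigid finite system}
Call a real section $f$ of $\O(d)$ {\it admissible} if its complex zeros $x_\sigma$ are simple, the values $t(x_\sigma)$ are finite, and two zeros with the same value are complex conjugate. Let $\theta$ vary in a real interval on which $\Delta(\theta,1)\neq0$, and let $x_\tau(\theta)$, $1\leq\tau\leq n$, be the branches of $t^{-1}(\theta)$. Let $\cH_f$ be the space of functions
\[
e+\sum_\sigma\gamma_\sigma\log|t(x_\sigma)-\theta|.
\]
Here and below, coefficients indexed by complex points are real and invariant under conjugation. For admissible $f$ the function determines its coefficients. The norm of $\hat f$ is a polynomial in $\theta$, so
\begin{equation}\label{norm}
\sum_\tau\log|\hat f(x_\tau(\theta))|=\sum_\sigma\log|t(x_\sigma)-\theta|+\text{const}.
\end{equation}
Fix an admissible section $f_0$ vanishing on $D$. A general one will do.

\begin{lem}\label{arch}
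There are admissible sections $f_1,\ldots,f_J$ and points $\theta_1,\ldots,\theta_I$, over which no $f_j$ $(j\geq0)$ vanishes, with the following properties. Write $x_{j\sigma}$ for the zeros of $f_j$, and put
\[
\Gamma_{ij}(\gamma)=\sum_\sigma\gamma_\sigma\log|t(x_{j\sigma})-\theta_i|,\qquad
\Gamma'_{ij}(\gamma')=\sum_\tau\gamma'_\tau\log|\hat f_j(x_\tau(\theta_i))|.
\]
\begin{enumerate}
\item For $j\geq0$, a function in $\cH_{f_j}$ which vanishes at all $\theta_i$ is zero.
\item If $e_j+\Gamma_{ij}(\gamma_j)=e'_i+\Gamma'_{ij}(\gamma'_i)$ for all $i,j\geq1$, then all the numbers $\gamma_{j\sigma}$ and $\gamma'_{i\tau}$ are equal.
\end{enumerate}
\end{lem}
\begin{proof}
For a set of admissible sections, consider the functions $e'(\theta)$, $\gamma'_\tau(\theta)$ such that
\begin{equation}\label{inH}
e'(\theta)+\sum_\tau\gamma'_\tau(\theta)\log|\hat f(x_\tau(\theta))|\in\cH_f
\end{equation}
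for every $f$ in the set. The values of $f$ on a fiber can be prescribed. So, after shrinking the interval, finitely many sections determine $(e',\gamma')$ by Cramer's rule. The solutions then form a finite-dimensional space of real analytic functions. Enlarging the finite set to $f_1,\ldots,f_J$, we may assume that each solution satisfies \eqref{inH} for all admissible $f$.

Take $f$ vanishing at $x_\tau(\theta_0)$. Then $(\gamma'_\tau(\theta)-\text{const})\log|\theta-\theta_0|$ is analytic at $\theta_0$, so $\gamma'_\tau$ is constant. Next take general $f,f'$. By \eqref{inH}, $\sum_\tau\gamma'_\tau\,d\log(f/f')(x_\tau(\theta))$ is a rational differential in $\theta$. Since $X(\C)$ is connected, each branch $x_\tau$ can be continued to a given zero $x$ of $f$. This shows that $\gamma'_\tau$ is the residue at $t(x)$. So all $\gamma'_\tau$ equal one constant $\l$. By \eqref{norm}, $e'$ lies in every $\cH_f$, hence is constant, and all the coefficients $\gamma_\sigma$ of \eqref{inH} equal $\l$.

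Each value of $\theta$ imposes linear conditions on the finite-dimensional space $\prod_{j\geq1}\cH_{f_j}$. Finitely many values therefore give (2). Adding more of them gives (1).
\end{proof}

\section{Distribution of smooth values}\label{smooth}
\subsection{Parameters}
We choose large integers $r,R,A,A'$ in this order, then a small $\ve>0$, and finally we let $B\to\infty$. Put
\[
L=\log B,\quad m=B^{100},\quad T=L^{2A},\quad W=\prod_{\ell\leq1/\ve}\ell,\quad (Hm^d)^n=B^Re^{R/2}.
\]
The last equation defines $H$. We write $o(1)$ for a quantity whose absolute value has $\lim_{\ve\to0}\limsup_{B\to\infty}$ equal to $0$, uniformly in all other variables. The positive constants $C,c_0$ may change from line to line. In $m^C$ the exponent depends only on \S\ref{pencil}, and in $L^C$ it does not depend on $A,A'$. Thus $H$ exceeds every $m^C$ which occurs.

Put $\Lambda_0=H^0(\cX,\O(d)(-D))$ and $\Lambda_j=H^0(\cX,\O(d))$ for $j\geq1$. Choose a section $f^*$ of $\O(d)$ which restricts to a power of $\omega$ on $D$ and has no zero on $\cX_{(0,1)}$ over the primes dividing $W$. Define
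\begin{align*}
\cA_i&=\{a\text{ primitive}: a\equiv(0,1)\bmod W,\ \|a/m-(\theta_i,1)\|\leq\ve\},\\
\cF_j&=\{f\in f^*+W\Lambda_j:\|f/H-f_j\|\leq\ve\},
\end{align*}
with sup norms in fixed bases. For such $a$ and $f$, the value $f(a)$ is prime to $W$, and
\[
\log\frac{|\Nm f(a)|}{B^R}=S_{ij}+o(1),\qquad S_{ij}:=\frac R2+\sum_\tau\log|\hat f_j(x_\tau(\theta_i))|.
\]
We may assume $3\leq S_{ij}\leq R-3$.

Let $\cP$ be the set of primes in $(B,eB]$. Put $\Sigma=\sum_{\ell\in\cP}1/\ell\asymp1/L$, and
\[
\mu(\ell)=1/(\ell\Sigma),\qquad s(\ell)=\log(\ell/B)\in[0,1].
\]
Let $\rho_\nu$ be the density of a sum of $\nu$ independent uniform variables on $[0,1]$.

\subsection{Hecke characters of the fibers}
The primes of $\cP$ are small compared with the discriminant of $K_a$. We show that they are nevertheless equidistributed for most $a$. The method is a large sieve in the manner of \cite{DK}.

Let $\chi$ be a unitary Hecke character of $K_a$, with archimedean components $|z|^{it_v}(z/|z|)^{k_v}$. Its {\it frequency} is $\max(|t_v|+|k_v|)$. Call $\chi$ {\it moderate} if its frequency is at most $m$ and its conductor has norm at most $m^C$, with $C$ large enough for the moduli used below. We say that $\chi$ {\it comes from} a primitive Dirichlet character $\xi$ if $\chi=(\xi|\cdot|^{iu})\circ\Nm$ for a real $u$. Let $\l_\chi(N)$ be the coefficients of $L(s,\chi)$, and put
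\[
P_a(\chi)=\sum_{\ell\in\cP}\mu(\ell)\l_\chi(\ell).
\]

\begin{lem}\label{sieve}
Let $1\leq M\leq B^{1/(4r)}$. There is a set $\Xi_M$ of $O(M^{2r}L^C)$ Dirichlet characters such that, for all but $O(m^{9/5})$ vectors $a\in\bigcup\cA_i$, the algebra $K_a$ is a field and every moderate $\chi$ with $|P_a(\chi)|\geq1/M$ comes from an element of $\Xi_M$.
\end{lem}
\begin{proof}
Call $a,a'$ {\it independent} if the Galois group of the two fibers together is $S_n\times S_n$. A thin subset of $\Z^4$ has $O(m^{7/2}\log m)$ points of size $O(m)$ (\cite[\S13.1]{Se}). We discard the $O(m^{7/4}\log m)$ vectors which have more than $m^{7/4}$ dependent partners.

Let $a,a'$ be independent, with characters $\chi,\chi'$ which have the same pull-back to $K_aK_{a'}$. We claim that both come from one $\xi$. Regard them as characters of subgroups $\mathscr W_a,\mathscr W_{a'}$ of the Weil group $\mathscr W$ of $\Q$. Let $N_1,N_2$ be the normal subgroups belonging to the two Galois closures, so that $\mathscr W=N_1N_2$. The common restriction of $\chi,\chi'$ to $N_1\cap N_2$ is $\mathscr W$-invariant. Hence $(x,x')\mapsto\chi([x,x'])$ is bimultiplicative on $N_1\times N_2$. It is trivial for $x\in N_1\cap\mathscr W_{a'}$, and $S_{n-1}$ maps onto the abelianization of $S_n$. So it is trivial. Then $xx'\mapsto\chi(x)\chi'(x')$ is a character of $\mathscr W$ extending $\chi$ and $\chi'$. This proves the claim.

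Choose a maximal family $(a_\nu,\chi_\nu)$ such that the $a_\nu$ are pairwise independent, $\chi_\nu$ is moderate, $|P_{a_\nu}(\chi_\nu)|\geq1/M$, and no two $\chi_\nu$ come from the same $\xi$. For $\nu\neq\nu'$ consider $\sum\l_{\chi_\nu}(N)\overline{\l_{\chi_{\nu'}}(N)}N^{-s}$, summed over squarefree $N$. It is a Hecke $L$-function of the compositum times an Euler product which is $O(m^C)$ on $\mathrm{Re}\,s\geq3/4$. By the claim, the $L$-function is entire. The convexity bound gives
\[
\sum_{N\text{ squarefree}}\l_{\chi_\nu}(N)\overline{\l_{\chi_{\nu'}}(N)}e^{-N/B^r}\ll B^{3r/4}m^C.
\]
For $\nu=\nu'$ this sum is $O(B^rL^C)$. The family has $O(m^2)$ members, so for large $r$ this Gram matrix has norm $O(B^rL^C)$. On the other hand
\[
P_a(\chi)^r=\sum_Nb_N\l_\chi(N)+O(L^C/B),\qquad\sum_N b_N^2\ll L^CB^{-r},
\]
where the $b_N$ do not depend on $(a,\chi)$ and are supported on squarefree $N\leq(eB)^r$. Hence the family has $O(M^{2r}L^C)$ members. Let $\Xi_M$ consist of the $\xi$ from which some $\chi_\nu$ comes, and discard the vectors which are dependent on some $a_\nu$. The lemma follows from maximality.
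\end{proof}

\subsection{Marks and good vectors}
Let $Y$ be the set of closed points $y\in\cX$ with residue field $\mathbb F_\ell$, $\ell=\ell_y\in\cP$, such that $\Delta$ does not vanish at $t(y)$ and $\ell$ divides no conductor in $\Xi_T$. The last condition removes $L^{O(1)}$ primes. Put $\mu(y)=\mu(\ell_y)$ and $s(y)=s(\ell_y)$. Let $Y_a$ and $Y_f$ be the sets of points of $Y$ on $\cX_a$ and on $\dv f$.

A set of {\it marks} is a set $U$ of at most four points of $Y$ over distinct primes. Let $\ell_U$ be the product of these primes, and $s(U)=\sum_{y\in U}s(y)$. Put
\[
\cA_i(U)=\{a\in\cA_i:U\subset Y_a\},\qquad\cF_j(U)=\{f\in\cF_j:U\subset Y_f\}.
\]
Both have relative size $(1+o(1))/\ell_U$. Let $a$ be uniform in $\cA_i(U)$, let $a'$ be fixed, and let $Q\leq m^C$ be prime to $\ell_U$. Then
\begin{equation}\label{divis}
\P(Q\mid\Delta(a))+\P(Q\mid\det(a,a'))\ll Q^{-c_0}.
\end{equation}
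Indeed the primitive solutions lie in $O(1)^{\omega(Q)}$ sublattices of index at least a fixed power of $Q$, up to a constant, where $\omega(Q)$ is the number of prime factors. A sublattice of index $N$ has $O(m^2/N+1)$ primitive vectors of size $O(m)$. If $Q$ is prime to $W$ and $B$ is large, the constant in \eqref{divis} does not depend on $\ve$, since sublattices of index below $m^{1/2}$ can be counted asymptotically. With a smaller $c_0$, the bound holds for a product of boundedly many such factors.

Call $a$ {\it good} if the following hold.
\begin{description}
\item[(G1)] The conclusion of Lemma \ref{sieve} holds for $M=B^{1/(4r)}$ and for $M=T$.
\item[(G2)] If $\xi$ has conductor at most $L^{A'}$ and $|u|\leq T$, then $P_a((\xi|\cdot|^{iu})\circ\Nm)$ is within $T^{-2}$ of $B^{-iu}\int_0^1e^{-ius}ds$ for $\xi=1$, and of $0$ for $\xi\neq1$.
\item[(G3)] If $\xi\in\Xi_T$ has conductor $Q>L^{A'}$, then $\gcd(Q,\Delta(a)^2)\leq Q^{1/2}$.
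\item[(G4)] $\Theta(\Delta(a))\leq\ve^{c_0/2}$, where $\Theta(q)=\sum_{\ell\mid q,\,\ell\nmid W}1/\ell$.
\end{description}
In each $\cA_i(U)$ the good vectors have proportion $1-o(1)$. For (G1) this is Lemma \ref{sieve}, and for (G3) and (G4) it follows from \eqref{divis}. For (G2), the numbers $\#\cX_a(\mathbb F_\ell)$ with $\ell\nmid\ell_U$ are bounded and have mean $1+O(\ell^{-1/2})$ by Weil's bound. Their covariances are $O(1/B)$. By Chebyshev's inequality we may replace them by $1$, simultaneously for the $L^{O(1)}$ characters and a grid of $L^{O(1)}$ values of $u$. The Siegel--Walfisz theorem then applies.

{\it From now on $\cA_i$ and $\cA_i(U)$ denote their good parts.}

\subsection{Smooth values on one fiber}
Call $q\leq m^C$ {\it regular} if no $\xi\in\Xi_T$ has a conductor which exceeds $L^{A'}$ and divides $nq^2$. Let $z_a$ be the residue of $\zeta_{K_a}$ at $1$, and put $\pi_a(q)=\prod_{v\mid q}(1-1/\Nm v)$, a product over places of $K_a$. Landau's bound gives $z_a\ll L^n$.

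\begin{prop}\label{one}
Let $a$ be good, $Z\subset Y_a$ a set of at most two marks, and $q$ a regular multiple of $W\ell_Z\Delta(a)$. Put $R'=R-|Z|$. Let $\alpha\in O_a$ have all its conjugates $\asymp B^{R/n}$, and suppose that its divisor over the primes dividing $q$ is exactly $Z$. Choose $\delta\in q^2O_a$ at random with weight $\varphi(\delta L^AB^{-R/n})$, for a fixed smooth bump function $\varphi\geq0$. Then the probability that the divisor of $\alpha+\delta$ consists of $Z$ and $R'$ points of $Y_a$ over distinct primes not dividing $q$ is
\[
\frac{\Sigma^{R'}}{R'!\,z_a\pi_a(q)}\left(\rho_{R'}\Big(\log\frac{|\Nm\alpha|}{B^R}-s(Z)\Big)+o(1)\right).
\]
\end{prop}
\begin{proof}
The probability that $\ell^2\mid\Nm(\alpha+\delta)$ for some $\ell\in\cP$ prime to $q$ is $O(1/B)$. So repeated primes may be ignored.

Define a function $\Psi$ on the ideles of $K_a$ as follows. At infinity it is $\varphi((x-\alpha)L^AB^{-R/n})$. At $\ell\mid q$ it is the indicator of $\alpha+q^2O_a\otimes\Z_\ell$, and elsewhere it is the indicator of the units. We use the additive measure for which $K_a$ has covolume $1$ in the adeles, with the factors $(1-1/\Nm v)^{-1}$. Then the norm one idele class group has volume $z_a$. If $\Omega$ is the total weight of the $\delta$'s, we have
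\[
\int\Psi=(1+o(1))\frac{\ell_Z\,\Omega}{|\Nm\alpha|\,\pi_a(q)}.
\]
For points $y_1,\ldots,y_{R'}\in Y_a$ prime to $q$, let $x$ be the product of their uniformizers. Sum $\prod\mu(y_\nu)\sum_{\beta\in K_a^\times}\Psi(\beta/x)$ over all such tuples. The result is the required probability times $(1+o(1))R'!\,\Sigma^{-R'}\ell_Z\Omega/|\Nm\alpha|$. By Fourier inversion it also equals
\begin{equation}\label{fourier}
\frac1{z_a}\int\widehat\Psi(\chi)\big(P_a(\chi)+O(B^{-1/2})\big)^{R'}d\chi,\qquad\widehat\Psi(\chi)=\int\Psi\chi,
\end{equation}
where $d\chi$ is $du/2\pi$ on each line $\chi|\cdot|^{iu}$.

Only characters which are unramified outside $q$ and trivial on $1+q^2O_a\otimes\Z_\ell$ for $\ell\mid q$ occur. Those of frequency at most $\omega\geq1$ have measure $O(m^C\omega^n)$. At frequency $\omega$ we have $\widehat\Psi(\chi)\ll_k(1+\omega/L^A)^{-k}\int\Psi$ for all $k$. So the characters which are not moderate contribute $o(\int\Psi)$ to the integral. As $R$ is large, so do those with $|P_a(\chi)|<B^{-1/(4r)}$.

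By (G1) the remaining characters are of the form $(\xi|\cdot|^{iu})\circ\Nm$. The conductor of $\xi$ divides $nq^2$, since $O_a$ is \'etale outside $q$. Orthogonality of the characters modulo $nq^2\leq B^r$, applied to $P_a^r$, gives $\sum_\xi|P_a|^{2r}\ll L^C$ for each $u$. This disposes of $|u|>T$. If $|u|\leq T$ and $\xi\neq1$, then $|P_a|\leq1/T$ by (G1), (G2) and the regularity of $q$. These terms contribute $O(L^CT^{1+2r-R'})\int\Psi$. Finally, by (G2) and Fourier inversion on $\R$, the terms with $\xi=1$ contribute $\int\Psi$ times the stated value of $\rho_{R'}$, up to $o(\int\Psi)$.
\end{proof}

\subsection{Smooth values on several fibers}
Call $(f,a)$ an {\it edge} if the divisor of $f(a)$ is a sum of $R$ points of $Y_a$ over distinct primes. Let $E(f,a)$ be the set of these points. For $\nu=1,2$ put
\[
w_\nu(f,a)=(R-\nu)!\,\Sigma^{\nu-R}z_a\pi_a(W)
\]
if $(f,a)$ is an edge, and $w_\nu(f,a)=0$ otherwise. Thus $w_\nu\ll L^{R+n}$. Put $\rho_{ij}(Z)=\rho_{R-|Z|}(S_{ij}-s(Z))$. For $|Z|\leq2$ this is bounded away from zero.

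\begin{prop}\label{several}
Let $U$ be a set of marks. Let $l$ run over at most three indices, and let $Z_l\subset U$ have one or two elements. Let the $a^l$ be independent and uniform in $\cA_{i_l}(Z_l)$. We also allow $a^1\in\cA_{i_1}$ to be a fixed vector with $U\cap Y_{a^1}=Z_1$. Then
\[
\E_{(a^l)}\Big|\E_{f\in\cF_j(U)}\prod_lw_{|Z_l|}(f,a^l)-\prod_l\rho_{i_lj}(Z_l)\Big|=o(1).
\]
\end{prop}
\begin{proof}
Put $q=W\ell_U\prod_l|\Delta(a^l)|\prod_{l<l'}|\det(a^l,a^{l'})|$. We may assume that $U\cap Y_{a^l}=Z_l$, that the determinants are at least $m^2L^{-A/4}$ in absolute value, and that $q$ is regular. Indeed, by \eqref{divis}, (G3) and the choice of $A'$, these conditions fail with probability $O_\ve(L^{-A/4})$, while the product of the weights is $O(L^{3(R+n)})$.

Choose independent $\delta_l\in q^2O_{a^l}$ as in Proposition \ref{one}. There is $h_l\in W\ell_U\Lambda_0$ with $h_l(a^l)=\delta_l$, $h_l(a^{l'})=0$ for $l'\neq l$, and $\|h_l\|\ll HL^{-A/2}$. To see this, take $h_l=W\ell_Uh'\prod_{l'\neq l}G_{a^{l'}}$ with $h'$ vanishing on $D$. By the choice of $d$, the value $h'(a^l)$ can be any multiple of $\Delta(a^l)$. The bound on the determinants gives a real solution of the stated size, and an integral solution lies within $m^C$ of it.

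Translation by $\sum h_l$ changes the uniform measure on $\cF_j(U)$ by $O_\ve(L^{-A/2})$ in total variation. So we may replace each $f(a^l)$ by $f(a^l)+\delta_l$, and these are independent for fixed $f$. We may ignore edges containing a point outside $U$ over a prime dividing $q$, since they have probability $O(1/B)$. For a proportion $1-O(\Theta(q))$ of the $f$, the divisor of every $f(a^l)$ over $q$ is exactly $Z_l$, and the other $f$ contribute nothing. Also $\pi_{a^l}(W)/\pi_{a^l}(q)=e^{O(\Theta(q))}$. By Proposition \ref{one} the inner difference is therefore $o(1)+O(e^{C\Theta(q)}-1)$.

The factor $\ell_U$ and a fixed $\Delta(a^1)$ contribute $o(1)$ to $\Theta(q)$, by (G4). For the rest of $q$, \eqref{divis} bounds the expectation of $e^{C\Theta}-1$ by $\sum_{Q>1/\ve}O(1)^{\omega(Q)}Q^{-1-c_0}=o(1)$.
\end{proof}

\section{Proof of Main Theorem : Part 1}\label{pf1}
In this section we prove Proposition \ref{key}, and hence Theorem \ref{sk}.

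\subsection{The linear system}
For a horizontal curve $E$, Dirichlet's unit theorem gives
\[
c_E(u)=\sum_{v\nmid\infty}c_E(v)\ord_v(u)+\sum_\sigma\gamma_\sigma\log|\sigma(u)|,\qquad\sum_\sigma\gamma_\sigma=0.
\]
For $E=\cX_a$ we denote the vector $(\gamma_\sigma)$ by $\gamma'_a$. For the components of $\dv f$ we collect these vectors into one vector $\gamma_f$. If $f\in\cF_j$, its zeros are simple and are labeled by those of $f_j$. Our task is to find $f\in\cF_0$ with horizontal divisor and $\gamma_f=0$.

Let $(f,a)$ be an edge. Every vertical curve meets $\cX_a$, and $f(a)$ is divisible by no $\ell\in\cP$. So $\dv f$ is horizontal. It is regular and transversal to $\cX_a$ at the points of $E(f,a)$. Apply $c$ to the tame symbols of $\{\hat f,G_a/G_1\}$. The terms coming from the zeros of $G_1$ are sums of a function of $f$ and a function of $a$. We distribute them equally over the $R$ points. We obtain functions $\phi_f$ on $Y_f$ and $\phi'_a$ on $Y_a$ such that on every edge, with $\theta=a_0/a_1$,
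\begin{multline}\label{star}
\sum_{y\in E(f,a)}\phi_f(y)+\sum_\sigma\gamma_{f\sigma}\log|t(x_\sigma)-\theta|\\
=\sum_{y\in E(f,a)}\phi'_a(y)+\sum_\tau\gamma'_{a\tau}\log|\hat f(x_\tau(\theta))|=:\Phi(f,a).
\end{multline}
For $a\in\cA_i$ and $f\in\cF_j$ the two archimedean terms are $\Gamma_{ij}(\gamma_f)+o(\|\gamma_f\|)$ and $\Gamma'_{ij}(\gamma'_a)+o(\|\gamma'_a\|)$.

The equality of the two sides is preserved if we subtract one function on $Y$ from all $\phi_f$ and $\phi'_a$. We do this so as to minimize
\[
\cN=\max_a\max(\|\phi'_a\|_\infty,\|\gamma'_a\|),
\]
and we rescale so that $\cN$ is $0$ or $1$.

\subsection{An integral operator}
Put $k_{ij}(s,s')=\rho_{R-2}(S_{ij}-s-s')/\rho_{R-1}(S_{ij}-s)$, and define an operator on $C[0,1]$ by
\[
(\cT_{ij}\psi)(s)=\psi(s)+(R-1)\int_0^1k_{ij}(s,s')\psi(s')\,ds'.
\]
It is the identity plus a compact operator, so it has closed range. We write $k_{ij}(y,y')$ for $k_{ij}(s(y),s(y'))$.

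\begin{lem}\label{fred}
\begin{enumerate}
\item If $\cT_{ij}\psi+\alpha=0$ with $\alpha\in\R$, then $\psi(s)=\l s+\eta$ and $\l S_{ij}+R\eta+\alpha=0$.
\item If $\sum\gamma_\sigma=0$, then $\|\psi\|+\|\gamma\|\ll\max_i\|\cT_{ij}\psi+\Gamma_{ij}(\gamma)\|$ for each $j\geq0$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $(s_1,\ldots,s_R)$ be uniform on the slice $\sum s_\nu=S_{ij}$ of the unit cube, and put $\zeta=\sum\psi(s_\nu)+\alpha$. The hypothesis of (1) says that $\E(\zeta\mid s_\nu)=0$ for each $\nu$. Hence $\E\zeta^2=0$. So $\psi(s)+\psi(s')$ depends only on $s+s'$, and (1) follows. For (2) it is enough to prove injectivity. An element of the kernel has $\l S_{ij}+R\eta+\Gamma_{ij}(\gamma)=0$ for all $i$. By \eqref{norm} and Lemma \ref{arch} (1), $\gamma_\sigma+\l=0$ for all $\sigma$. Thus $\l$, $\gamma$ and $\eta$ vanish.
\end{proof}

\subsection{Typical points}
By a {\it law with marks $U$} we mean the uniform measure on $\cF_j(U)$, or this measure conditioned on $(f,a^1)$ being an edge, for a fixed good $a^1$ with $|U\cap Y_{a^1}|\in\{1,2\}$. By Proposition \ref{several} the latter has density $O(L^C)$ with respect to the former.

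Let $\vartheta$ be a bounded function on $Y$. Under the uniform measure, the events $y\in Y_f$ over unmarked primes are pairwise independent, up to a negligible error. Chebyshev's inequality gives, under either kind of law and with probability $1-O(B^{-1/3})$,
\begin{equation}\label{sample}
\sum_{y\in Y_f}\mu(y)\vartheta(y)=\sum_{y\in Y}\frac{\mu(y)}{\ell_y}\vartheta(y)+O(B^{-1/4}\|\vartheta\|_\infty).
\end{equation}
For the measure $\mu(y)/\ell_y$ on $Y$, the function $s$ is asymptotically uniform on $[0,1]$.

For $y,y'\in Y_f$ and a bounded function $h(a,y,y')$ put
\[
d_i^h(f;y,y')=\E_{a\in\cA_i(y,y')}w_2(f,a)h(a,y,y'),\qquad\bar h(y,y')=\E_{a\in\cA_i(y,y')}h(a,y,y').
\]
Both are taken to be $0$ if $\ell_y=\ell_{y'}$. Since $w_1=(R-1)w_2/\Sigma$, we have
\begin{equation}\label{count}
\E_{a\in\cA_i(y)}\,w_1(f,a)\!\!\sum_{y'\in E(f,a)\setminus y}\!\!h=(R-1)\sum_{y'\in Y_f}(1+o(1))\mu(y')d_i^h(f;y,y').
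\end{equation}
Under any law with at most three marks, one of which is $y$, we claim
\begin{equation}\label{lln}
\E_f\sum_{y'\in Y_f}\mu(y')\big|d_i^h(f;y,y')-\rho_{ij}(y,y')\bar h(y,y')\big|=o(\|h\|_\infty).
\end{equation}
The points $y'$ over marked primes or on $\cX_{a^1}$ contribute $O(\|h\|_\infty L^C/B)$. Any other $y'$ lies in $Y_f$ with probability $(1+o(1))/\ell_{y'}$. Add it to the marks and expand the square of the difference. Proposition \ref{several}, with one, two and three vectors, shows that the expectation of the square is $o(\|h\|_\infty^2)$. This proves \eqref{lln}.

We apply this with $h=1$ and with
\[
h(a,y,y')=\phi'_a(y)+(R-1)\phi'_a(y')+\Gamma'_{ij}(\gamma'_a).
\]
The mean of the latter over $y'\in E(f,a)\setminus y$ is $\Phi(f,a)+o(\cN)$. For this $h$ put
\[
\beta_{ij}(y)=\sum_{y'\in Y}\frac{\mu(y')}{\ell_{y'}}k_{ij}(y,y')\bar h(y,y')=O(\cN).
\]
This function does not depend on $f$. Let $\delta=\delta(\ve)$ tend to $0$ slowly. Call $y\in Y_f$ {\it typical} if for all $i$
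\begin{gather}
\sum_{y'\in Y_f}\mu(y')\big|d_i^1(f;y,y')-\rho_{ij}(y,y')\big|\leq\delta,\label{t1}\\
\big|\E_{a\in\cA_i(y)}w_1(f,a)\Phi(f,a)-\rho_{ij}(y)\beta_{ij}(y)\big|\leq\delta\cN.\label{t2}
\end{gather}
Let $Y_f^\circ$ be the set of typical points. Divide $[0,1]$ into intervals of length about $\delta^{1/2}$. Call $f$ {\it standard} if $\mu(Y_f\setminus Y_f^\circ)\leq\delta$, and \eqref{sample} holds for the functions $1$ and $\beta_{ij}$, cut off to the points with $s(y)$ in any one of these intervals.

By \eqref{sample}, \eqref{count} and \eqref{lln}, a given mark is typical with probability $1-o(\delta)$, under any law with at most three marks. Summing over one further mark, we obtain the following.

\begin{lem}\label{typical}
A uniform $f\in\cF_j$ is standard with probability $1-o(1)$. Let $a$ be good and $y\in Y_a$, and let $f$ be uniform among the elements of $\cF_j(y)$ for which $(f,a)$ is an edge. Then, with probability $1-o(1)$, $f$ is standard and $E(f,a)\subset Y_f^\circ$.
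\end{lem}

\subsection{Solving on the large curves}
\begin{lem}\label{large}
For each $j\geq0$ there are a function $b_j$ on $Y$ and a vector $\gamma_j$ of sum zero, both $O(\cN)$, such that every standard $f\in\cF_j$ satisfies
\[
\phi_f=b_j+o(\cN)\ \text{ on }Y_f^\circ,\qquad\gamma_f=\gamma_j+o(\cN).
\]
\end{lem}
\begin{proof}
Put $\cN_f=\cN+\|\gamma_f\|+\max_{Y_f^\circ}|\phi_f|$. Fix $y\in Y_f^\circ$. Average \eqref{star} over $a\in\cA_i(y)$ with the weight $w_1(f,a)$, keeping only the edges with $E(f,a)\subset Y_f^\circ$. By \eqref{count} and \eqref{t1}, the total weight is $\rho_{ij}(y)+o(1)$, and the omitted edges have weight $o(1)$. Using \eqref{t2} on the right, we get
\begin{equation}\label{eqf}
\phi_f(y)+(R-1)\sum_{y'\in Y_f^\circ}\mu(y')k_{ij}(y,y')\phi_f(y')+\Gamma_{ij}(\gamma_f)=\beta_{ij}(y)+o(\cN_f).
\end{equation}
The case $i=1$ shows that $\phi_f(y)=\beta_{1j}(y)+\psi_f(s(y))+o(\cN_f)$, where $\psi_f$ has Lipschitz norm $O(\cN_f)$. Substitute this in \eqref{eqf}, and average over the $y\in Y_f^\circ$ with $s(y)$ in each of the short intervals. Since $f$ is standard, this gives
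\[
\cT_{ij}\psi_f+\Gamma_{ij}(\gamma_f)=\tilde\beta_{ij}+o(\cN_f)\quad\text{on }[0,1],
\]
where $\tilde\beta_{ij}=O(\cN)$ is a step function which does not depend on $f$. Lemma \ref{fred} (2) gives $\cN_f=O(\cN)$. Applied to a difference, it shows that the pairs $(\psi_f,\gamma_f)$ of any two standard $f$ differ by $o(\cN)$. Define $b_j=\beta_{1j}+\psi_f\circ s$ and $\gamma_j=\gamma_f$ from one of them.
\end{proof}

\subsection{Solving on the small curves}
Suppose $\cN=1$. Fix $j\geq1$, $a\in\cA_i$ and $y\in Y_a$, and choose $f$ as in the second part of Lemma \ref{typical}. The bounded quantity
\[
\sum_{y'\in E(f,a)}(\phi'_a-b_j)(y')+\alpha,\qquad\alpha=\Gamma'_{ij}(\gamma'_a)-\Gamma_{ij}(\gamma_j),
\]
is $o(1)$ with probability $1-o(1)$, by \eqref{star} and Lemma \ref{large}. By Proposition \ref{several}, a point $y'\in Y_a$ over another prime lies in $E(f,a)$ with probability $(R-1)\mu(y')(k_{ij}(y,y')+o(1))$. Taking expectations, we get, for {\it every} $y\in Y_a$,
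\[
(\phi'_a-b_j)(y)+(R-1)\sum_{y'\in Y_a}\mu(y')k_{ij}(y,y')(\phi'_a-b_j)(y')+\alpha=o(1).
\]
Hence $\phi'_a-b_j=\psi\circ s+o(1)$, with $\psi$ of bounded Lipschitz norm. By (G2), $s$ is asymptotically uniform on $(Y_a,\mu)$, so $\cT_{ij}\psi+\alpha=o(1)$. Lemma \ref{fred} (1) and the closed range give bounded numbers $\l_{aj},\eta_{aj}$ with
\begin{equation}\label{affine}
\phi'_a-b_j=\l_{aj}s+\eta_{aj}+o(1)\ \text{ on }Y_a,\qquad\l_{aj}S_{ij}+R\eta_{aj}+\alpha=o(1).
\end{equation}
In particular $b_j-b_1$ is within $o(1)$ of an affine function of $s$ on each $Y_a$. Any three marks lie in one $Y_a$. Therefore $b_j-b_1=\l_js+\eta_j+o(1)$ on all of $Y$, with $\l_1=\eta_1=0$. Now \eqref{affine} becomes
\[
R\eta_j+\l_jS_{ij}+\Gamma_{ij}(\gamma_j)=R\eta_{a1}+\l_{a1}S_{ij}+\Gamma'_{ij}(\gamma'_a)+o(1).
\]
Choose any one $a$ in each $\cA_i$. By \eqref{norm} we have an approximate solution of the fixed linear system in Lemma \ref{arch} (2). So all the numbers $\gamma_{j\sigma}+\l_j$ and $\gamma'_{a\tau}+\l_{a1}$ agree up to $o(1)$. The vectors $\gamma_j,\gamma'_a$ have sum zero and $\l_1=0$. Hence $\gamma_1$, $\gamma'_a$ and $\l_{a1}$ are $o(1)$, and the equation with $j=1$ gives $\eta_{a1}=o(1)$. Thus $\phi'_a-b_1$ and $\gamma'_a$ are $o(1)$ for every $a$. For small $\ve$ and large $B$ this contradicts the minimality of $\cN$.

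Therefore $\cN=0$. By Lemma \ref{typical} there is a standard $f\in\cF_0$. It lies on an edge, so its divisor is horizontal, and it restricts to a power of $\omega$ on $D$. Lemma \ref{large} gives $\gamma_f=0$. This proves Proposition \ref{key}.\qed

\section{Proof of Main Theorem : Part 2}\label{pf2}
We use three results of two-dimensional class field theory. Let $X$ be a curve over a number field $k$, with regular projective model $\cX$. Let $F$ and $F_v$ be the function fields of $X$ and of $X_v=X\times_kk_v$.
\begin{description}
\item[(K1)] The map $H^3(F,\Z/p^\nu(2))\to\prod_vH^3(F_v,\Z/p^\nu(2))$ is injective, where $v$ runs over all places (\cite[Theorem 0.8]{Ka1}).
\item[(K2)] Let $v$ be finite. The residue maps embed the classes in $H^3(F_v,\Z/p^\nu(2))$ which are unramified on $X_v$ into the kernel of $\bigoplus_D\mathrm{Br}(\kappa(D))[p^\nu]\to\bigoplus_y\Z/p^\nu$. Here $D$ and $y$ run over the components and closed points of the fiber of $\cX$ over $v$ (\cite[Proposition 5.2]{Ka1}). The case $v\mid p$ is included.
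\item[(K3)] $\mathrm{CH}_0(\cX)$ is finite (\cite{Bl}, \cite{KS}).
\end{description}

\subsection{The local conditions}
Let $\reg:K_2(X)\to H^1(k,V(2))$ be the \'etale regulator. Its values are unramified at the good places $v\nmid p$, because $V(1)^{G_{k_v}}=0$ there. For a finite place $v$, let $\cC_v$ be the kernel of $\dv$ on $\bigoplus\kappa(D)^\times$, where $D$ runs over the components over $v$. The tame symbols give $\partial_v:K_2(X)\to\cC_v$. Let $\chi_v\in H^1(k_v,\Z_p)$ be the unramified character sending Frobenius to $1$. For $e\in V^{G_{k_v}}$ put
\[
\l_e(\xi)=\langle\chi_v\cup e,\reg(\xi)\rangle_v,
\]
where the bracket is the local Tate pairing.

\begin{lem}\label{local}
\begin{enumerate}
\item If $\partial_v\xi=0$, then $\l_e(\xi)=0$.
\item If $\l_e$ vanishes on a set of $\xi$ whose boundaries span $\cC_v\otimes\Q$, then $e=0$.
\end{enumerate}
\end{lem}
\begin{proof}
Lift $e$ to $\tilde e\in H^1(X_v,\Q_p)$. Let $x,x'$ be points over a finite extension $K$ of $k_v$. Then $\tilde e|_x-\tilde e|_{x'}$ is the image of the Kummer class of $x-x'$ under $e:V^*\to\Q_p$. This Kummer class is zero if $v\nmid p$, and lies in $H^1_e$ if $v\mid p$ (\cite[\S3]{BK}). As $H^1_e(K,\Q_p)=0$, the difference vanishes. So, after subtracting a constant class and scaling, $\tilde e$ lies in $H^1(X_v,\Z_p)$ and vanishes at every closed point.

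Let $H_\nu$ be the image of $H^3(X_v,\Z/p^\nu(2))$ in the cohomology of $F_v$. The cup product with $\tilde e$ kills the classes supported at closed points, so it defines a character of $H_\nu$. By Poincar\'e and Tate duality, the order of this character tends to infinity with $\nu$ if $e\neq0$. Its value on $\chi_v\cup\xi$ is $\pm\l_e(\xi)$ modulo $p^\nu$.

Let $\Gamma$ be the graph whose vertices are the components and closed points over $v$, and whose edges are the places of the fields $\kappa(D)$. By the Hasse principle for their Brauer groups, the kernel in (K2) is $H_1(\Gamma,\Z/p^\nu)$. The residues of $\chi_v\cup\xi$ are the cyclic algebras $\pm\chi_v\cup\partial_D\xi$. Their invariants are the reduction of the image of $\partial_v\xi$ under
\[
\cC_v\longrightarrow H_1(\Gamma,\Z),\qquad(u_D)\longmapsto\pm(\deg(w)\ord_w(u_D))_w.
\]
This proves (1). The map has finite cokernel, since each $\kappa(D)$ has finite class number. Under the hypothesis of (2), the character of $H_\nu$ is therefore killed by an integer independent of $\nu$. Hence $e=0$.
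\end{proof}

Now let $k=\Q$, and suppose that $X$ has a rational point. By Theorem \ref{sk}, a multiple of any element of $\cC_v$ is the full tame symbol of an element of $K_2(F)$, and that element comes from $K_2(X)$. So there are $\xi\in K_2(X)$ with $\partial_{v'}\xi=0$ for $v'\neq v$ whose boundaries $\partial_v\xi$ span $\cC_v\otimes\Q$. By Lemma \ref{local} (2), the map $e\mapsto\chi_v\cup e$ is injective. Its image lies in $H^1_f(k_v,V)$, which has the same dimension as $V^{G_{k_v}}$. For $v=p$ this is because $\mathrm{Fil}^0D_{\mathrm{dR}}(V)=D_{\mathrm{dR}}(V)$. Hence
\begin{equation}\label{hf}
H^1_f(k_v,V)=\chi_v\cup V^{G_{k_v}}.
\end{equation}

Let $\psi\in H^1_f(\Q,V)$, with local components $\chi_v\cup e_v$. For the elements $\xi$ above, global reciprocity and Lemma \ref{local} (1) give $\l_{e_v}(\xi)=0$. So $e_v=0$ for every $v$. Thus $\psi\in\Sha^1(G_S,V)$, where $S$ consists of $p$, $\infty$ and the bad primes of $\cX$.

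\subsection{Vanishing of $\Sha^2$}
By Poitou--Tate duality it remains to show $\Sha^2(G_S,V(2))=0$. Put $\cU=\cX\otimes\Z[1/S]$ and $V_0=H^1(\overline X,\Z_p)$. The section given by the rational point splits the cohomology of $\cU$ over $\Z[1/S]$. It makes $H^2(G_S,V_0(2))$ a direct summand of $H^3(\cU,\Z_p(2))$, and the projection to this summand kills the classes supported on the section.

Define $SK(\cU)$ as in \S\ref{rec}. The Kummer and Gysin maps give a class map $SK(\cU)\to H^3(\cU,\Z_p(2))$. We claim that its projection to $H^2(G_S,V_0(2))$ has torsion image. Indeed, the divisor on $\cX$ of an element of $SK(\cU)$ lies over $S$. After modifying the element by an $S$-unit on the section, this divisor has degree zero on each fiber. It is then torsion in $\mathrm{CH}_0$ of the fiber. So a multiple of the element comes from $SK(\cX)$, and Theorem \ref{sk} applies.

Let $\eta\in H^2(G_S,V_0(2))$ be trivial at the places of $S$. It is also trivial at the other places, being unramified there. By (K1), its reduction modulo $p^\nu$ dies in $F$. By purity it is the class of a family $(u_D)$ on $\cU$ with $\sum\dv(u_D)=p^\nu z$ for a zero-cycle $z$. Let $h$ be the order of the group in (K3), and write $hz=\sum\dv(u'_D)$ on $\cU$. Then $(u_D^h/u_D'^{\,p^\nu})$ defines an element of $SK(\cU)$ whose class is $h\eta$ modulo $p^\nu$. Thus $h\eta$ is congruent to a torsion element modulo $p^\nu$ for every $\nu$. Since $H^2(G_S,V_0(2))$ is a finitely generated $\Z_p$-module, $\eta$ is torsion. This proves Theorem \ref{main}.\qed

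\section{Selmer groups and syntomic regulators}
Let $X$ be a curve of genus $g$ over a number field $k$. Let $K_2(X)_\Z\subset K_2(F)$ be the kernel of all the tame symbols on a regular projective model. The \'etale regulator at a place over $p$ is the Bloch--Kato exponential of the syntomic regulator (\cite{Be}, \cite{NN}). For $V(2)$ the exponential identifies $H^1_{\mathrm{dR}}(X_v/k_v)$ with $H^1_f(k_v,V(2))$.

\begin{cor}\label{cor1}
For every $p$, the image of
\[
\reg_{\mathrm{syn}}:K_2(X)_\Z\otimes\Q_p\longrightarrow\bigoplus_{v\mid p}H^1_{\mathrm{dR}}(X_v/k_v)
\]
has dimension at most $g[k:\Q]$, which is half the dimension of the target. If $K_2(X)_\Z$ is finitely generated, then its rank is at most $g[k:\Q]$.
\end{cor}
\begin{proof}
The equality \eqref{hf} passes to direct summands and is compatible with Shapiro's lemma, so it holds over $k$. The group $H^1_f(k_v,V(2))$ is the annihilator of $H^1_f(k_v,V)$. By Lemma \ref{local} (1), $\reg$ maps $M=K_2(X)_\Z$ into $H^1_f(k,V(2))$. The first assertion now follows from Theorem \ref{main}.

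Let $M$ be finitely generated, and put $M'=H^0(X,\mathscr K_2)$. The quotient $M'/M$ lies in the direct sum of the finitely generated groups $\cC_v$. So $M\otimes\Z_p$ injects into $\varprojlim M'/p^\nu$. By Suslin \cite{Su}, $M'/p^\nu$ injects into $H^2(X,\Z/p^\nu(2))$. A closed point splits this group, up to bounded exponent, into the parts coming from $H^0$, $H^1$ and $H^2$ of $\overline X$. The last part has bounded order. The image of $M$ in the first has bounded exponent, since $K_2$ of a number field is torsion. Hence $M\otimes\Q_p$ injects into $H^1_f(k,V(2))$.
\end{proof}

The $p$-adic Beilinson conjecture also requires that no Selmer class be lost on passing to the places over $p$. In the cyclotomic tower this holds up to a bounded error.

\begin{cor}
Let $k_\nu$ be the layers of the cyclotomic $\Z_p$-extension of $k$. The kernel of
\[
H^1_f(k_\nu,V(2))\longrightarrow\bigoplus_{v\mid p}H^1_{\mathrm{dR}}(X/k)\otimes_kk_{\nu,v}
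\]
has bounded dimension. So the image has dimension $g[k_\nu:\Q]+O(1)$.
\end{cor}
\begin{proof}
By Theorem \ref{main} over $k_\nu$ and duality, $H^2(G_{k_\nu,S},V(2))$ injects into the sum of the local groups. Its dimension is therefore bounded, and so the second Iwasawa cohomology is a torsion module. This property does not change under Tate twists. Hence $H^2(G_{k_\nu,S},V)$ has bounded dimension, and by duality so has $\Sha^1(G_{k_\nu,S},V(2))$. The latter group contains the kernel, because $H^1_f(k_{\nu,v},V(2))=0$ for $v\nmid p$.
\end{proof}

\begin{thebibliography}{CMPT}
\bibitem[AM]{AM} M. Asakura and K. Miyatani, {\it $F$-isocrystal and syntomic regulators via hypergeometric functions}, arXiv preprint, 2017.
\bibitem[Be]{Be} A. Besser, {\it Syntomic regulators and $p$-adic integration I}, Israel J. Math. 120 (2000).
\bibitem[Bl]{Bl} S. Bloch, {\it Algebraic $K$-theory and classfield theory for arithmetic surfaces}, Ann. of Math. 114 (1981).
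\bibitem[BK]{BK} S. Bloch and K. Kato, {\it $L$-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift I, 1990.
\bibitem[CMPT]{CMPT} T. Chinburg, L. Moret-Bailly, G. Pappas and M. Taylor, {\it Finite morphisms to projective space and capacity theory}, J. reine angew. Math. 727 (2017).
\bibitem[DK]{DK} W. Duke and E. Kowalski, {\it A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations}, Invent. Math. 139 (2000).
\bibitem[FP]{FP} J.-M. Fontaine and B. Perrin-Riou, {\it Autour des conjectures de Bloch et Kato}, Motives, Proc. Sympos. Pure Math. 55, Part 1, 1994.
\bibitem[Ga]{Ga} H. Garland, {\it A finiteness theorem for $K_2$ of a number field}, Ann. of Math. 94 (1971).
\bibitem[Ja]{Ja} U. Jannsen, {\it On the $\ell$-adic cohomology of varieties over number fields and its Galois cohomology}, Galois groups over $\Q$, 1989.
\bibitem[Ka1]{Ka1} K. Kato, {\it A Hasse principle for two dimensional global fields}, J. reine angew. Math. 366 (1986).
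\bibitem[Ka2]{Ka2} K. Kato, {\it $p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004).
\bibitem[KS]{KS} K. Kato and S. Saito, {\it Unramified class field theory of arithmetical surfaces}, Ann. of Math. 118 (1983).
\bibitem[Ki]{Ki} G. Kings, {\it The Tamagawa number conjecture for CM elliptic curves}, Invent. Math. 143 (2001).
\bibitem[LL]{LL} A. K. Lenstra and H. W. Lenstra (eds.), {\it The development of the number field sieve}, Lecture Notes in Math. 1554, 1993.
\bibitem[NN]{NN} J. Nekov\'a\v r and W. Nizio{\fontencoding{OT1}\selectfont\char32l}, {\it Syntomic cohomology and regulators for varieties over $p$-adic fields}, arXiv:1309.7620.
\bibitem[PR]{PR} B. Perrin-Riou, {\it Fonctions $L$ $p$-adiques des repr\'esentations $p$-adiques}, Ast\'erisque 229 (1995).
\bibitem[SS]{SS} S. Saito and K. Sato, {\it A $p$-adic regulator map and finiteness results for arithmetic schemes}, arXiv:math/0612081.
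\bibitem[Sa]{Sa} K. Sato, {\it \'Etale cohomology of arithmetic schemes and zeta values of arithmetic surfaces}, arXiv:2001.09845.
\bibitem[Se]{Se} J.-P. Serre, {\it Lectures on the Mordell--Weil theorem}, Vieweg, 1989.
\bibitem[Su]{Su} A. A. Suslin, {\it Algebraic $K$-theory and the norm-residue homomorphism}, J. Soviet Math. 30 (1985).
\bibitem[Ta]{Ta} J. Tate, {\it Relations between $K_2$ and Galois cohomology}, Invent. Math. 36 (1976).
\bibitem[Za]{Za} D. Zagier, {\it Polylogarithms, Dedekind zeta functions and the algebraic $K$-theory of fields}, Arithmetic algebraic geometry (Texel, 1989), 1991.
\end{thebibliography}
\end{document}
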